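\documentclass[12pt]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\setlist[enumerate,1]{label={(\alph*)}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\Cut}{Cut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\length}{length}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Displaceability in magnetic cotangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a sublevel set of a fibrewise convex Hamiltonian on a magnetic cotangent bundle is stably displaceable if and only if its energy is below Ma\~n\'e's critical value. It follows that every compact set has finite $\pi_1$-sensitive Hofer-Zehnder capacity whenever the magnetic form has no bounded primitive on the universal cover. Groman and Merry proved this finiteness for orientable bases and forms that are not weakly exact. If the base has zero Euler characteristic and dimension at least four, then no stabilisation is needed, as predicted by Cieliebak, Frauenfelder and Paternain. On the two-torus we show that their prediction fails.
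\end{abstract}

\maketitle

\section{Introduction}

A magnetic field on a manifold $N$ is a closed 2-form $\sigma$. The phase space of a charge moving in this field is the \textit{magnetic cotangent bundle}, that is, $\pi\colon T^*N\to N$ with the symplectic form
$$
\omega_\sigma:=-d\lambda+\pi^*\sigma,
$$
where $\lambda=p\,dq$. Throughout, $N$ is closed and connected, of dimension $n\ge2$, and need not be orientable. The form $\sigma$ is \textit{weakly exact} if its lift $\widetilde\sigma$ to the universal cover $\widetilde N$ is exact.

For orientable $N$, Groman and Merry \cite{GM} identified the symplectic cohomology of $(T^*N,\omega_\sigma)$ with a twisted homology of the free loop space. By work of Albers, Frauenfelder and Oancea \cite{AFO}, this homology vanishes if $\sigma$ is not weakly exact. The geometric outcome was the following.

\begin{thm}[Groman and Merry \cite{GM}]\label{thm:gm}
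If $N$ is orientable and $\sigma$ is not weakly exact, then all compact subsets of $(T^*N,\omega_\sigma)$ have finite $\pi_1$-sensitive Hofer-Zehnder capacity.
\end{thm}

Their invariant does not depend on the energy, and the argument says nothing about weakly exact forms. In this paper we replace the vanishing of symplectic cohomology by a geometric property, and we find the exact energy at which this property is lost.

A compact subset $K$ of a symplectic manifold $M$ is \textit{displaceable} if $\Phi(K)\cap K=\emptyset$ for some compactly supported Hamiltonian diffeomorphism $\Phi$. It is \textit{stably displaceable} if $K\times S^1$ is displaceable in $M\times T^*S^1$. We call a smooth function $H\colon T^*N\to\R$ \textit{convex} if it is proper, bounded below and convex on each fibre. Put $K_k:=\{H\le k\}$. The \textit{Ma\~n\'e critical value} of $H$ is
$$
c=c(H,\sigma):=\inf_{d\theta=\widetilde\sigma}\ \sup_{q\in\widetilde N}\widetilde H(q,\theta_q),
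$$
where $\widetilde H$ is the lift of $H$ and $\inf\emptyset=\infty$. Thus $c=\infty$ precisely when $\widetilde\sigma$ has no bounded primitive, a condition that does not involve $H$. The main theorem is the following.

\begin{thm}\label{thm:main}
Let $\sigma$ be any closed 2-form on $N$ and let $H$ be convex. Then $K_k$ is stably displaceable in $(T^*N,\omega_\sigma)$ if and only if $k<c$. In particular, all compact subsets are stably displaceable if and only if $\widetilde\sigma$ has no bounded primitive.
\end{thm}

Stably displaceable sets have finite capacity by a theorem of Schlenk \cite{Schlenk}. So Theorem \ref{thm:main} strengthens the conclusion of Theorem \ref{thm:gm}, and it also weakens the hypotheses.

\begin{cor}\label{cor:hz}
The $\pi_1$-sensitive Hofer-Zehnder capacity of $K_k$ is finite for every $k<c$. If $\widetilde\sigma$ has no bounded primitive, then it is finite for every compact subset of $T^*N$.
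\end{cor}

The last hypothesis holds if $\sigma$ is not weakly exact. It also holds if $\sigma$ is not exact and $\pi_1(N)$ is amenable \cite{Paternain}. The range $k<c$ cannot be enlarged in general: for the kinetic energy on a hyperbolic surface, with $\sigma$ the area form, the capacity is infinite for all $k>c$ (see \cite{Bimmermann}).

Cieliebak, Frauenfelder and Paternain \cite[\S1]{CFP} proposed, as part of their ``paradigms'', that energy levels below $c$ are displaceable without stabilisation if $\chi(N)=0$. We confirm this in dimensions four and higher, and in all dimensions in the setting of Theorem \ref{thm:gm}.

\begin{thm}\label{thm:unstable}
Suppose that $\chi(N)=0$ and that one of the following holds:
\begin{enumerate}
\item $n\ge4$;
\item $\sigma$ is not weakly exact;
\item $N$ is orientable and $c=\infty$.
\end{enumerate}
Then $K_k$ is displaceable if and only if $k<c$.
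\end{thm}

Some hypothesis of this kind is necessary, because the prediction is false in dimension two.

\begin{thm}\label{thm:counter}
Let $H=\frac12|p|^2$ on the flat torus $\T^2$. There is an exact 2-form $\sigma$ with $c=\frac12$, and an $\varepsilon>0$, such that neither $K_k$ nor $H^{-1}(k)$ is displaceable for any $k>\frac12-\varepsilon$.
\end{thm}

\begin{rem}
If $\chi(N)\neq0$, then $K_k$ is displaceable exactly when it misses a fibre (Lemma \ref{lem:e0}). So displaceability of $K_k$ is now decided whenever $n\ge4$. We have not been able to decide whether Theorem \ref{thm:unstable} holds for all 3-manifolds when $c<\infty$. Remark \ref{rem:three} explains the difficulty.
\end{rem}

We now compare these statements with earlier work. Laudenbach and Sikorav \cite{LS} and Polterovich \cite{Polterovich} showed that the zero section is displaceable if $\sigma\ne0$ and $\chi(N)=0$. After stabilising as in \cite{Macarini,Schlenk}, this gives Theorem \ref{thm:main} for sufficiently small kinetic energy. As far as we know, displaceability on the whole range $k<c$ was previously available only for $\sigma=0$ and for special families, such as the homogeneous examples in \cite{BP,CFP}. In the other direction, non-displaceability for $k\ge c$ was proved for mechanical Hamiltonians in \cite{CFP,Merry11} with Rabinowitz Floer homology. That half of Theorem \ref{thm:main} is therefore essentially known, and we include a short proof for completeness. For Tonelli Hamiltonians, periodic orbits on almost every subcritical level are due to Contreras \cite{Contreras}, Merry \cite{Merry10}, and Asselle and Benedetti \cite{AB}; see \cite{ABM} for recent progress at low energy. Finally, \cite{GM} announces a sequel on capacities for weakly exact forms under a topological assumption on $N$. We are not aware that it has appeared.

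Here is the idea behind Theorem \ref{thm:main}. Below $c$ there is a disc whose magnetic flux exceeds the Finsler length of its boundary, that is, a disc of negative action. Novikov's principle of throwing out cycles, proved by Taimanov \cite{Taimanov}, pushes the whole family of constant loops into the region of negative action. We show that this can be done \textit{through diffeomorphisms}: there is a contractible loop in $\operatorname{Diff}(N)$ all of whose orbits have negative action. Its cotangent lift, corrected by an exact translation of the fibres, displaces $K_k\times S^1$. The construction uses no Floer theory, and we do not reprove the computation of symplectic cohomology in \cite{GM}.

\medskip
\textit{Outline:} Section \ref{sec:prelim} introduces negative discs and a criterion for displaceability. The loop of diffeomorphisms is built in Section \ref{sec:loops}. Theorems \ref{thm:main}, \ref{thm:unstable} and \ref{thm:counter} are proved in Sections \ref{sec:main}, \ref{sec:unstable} and \ref{sec:torus}. Section \ref{sec:applications} contains Corollary \ref{cor:hz} and other consequences.

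\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
We fix a Riemannian metric on $N$. Isotopies start at the identity. Hamiltonian vector fields are defined by $\omega_\sigma(X_F,\cdot)=dF$, so in canonical coordinates Hamilton's equations read
\begin{equation}\label{eq:hamilton}
\dot q=\partial_pF,\qquad \dot p=-\partial_qF+\sigma(\dot q,\cdot).
\end{equation}
A compact set that is displaced by a complete Hamiltonian flow is displaceable, since the Hamiltonian can be cut off. In particular, displaceable sets are stably displaceable. If a compact set is displaceable, then so is some compact neighbourhood of it.

Let $e_0:=\max_q\min_pH(q,p)$. Clearly $e_0\le c$.

\begin{lem}\label{lem:e0}
If $k<e_0$ then $K_k$ is displaceable. If $\chi(N)\ne0$ the converse holds.
\end{lem}
\begin{proof}
If $k<e_0$, then $K_k$ misses the fibres over a non-empty open set. Choose a Morse function $f$ whose critical points all lie in that set. Translation by a large multiple of $df$ displaces $K_k$.

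If $k>e_0$, then by convexity $K_k$ contains a smooth section. When $\chi(N)\ne0$, no isotopy removes a section from itself, by the self-intersection number (computed in the orientation cover if necessary). The case $k=e_0$ follows by passing to a neighbourhood.
\end{proof}

Suppose we wish to displace $K_k$ for some $k<c$. If $c=e_0$, the lemma does this. Otherwise we may increase $k$ and assume that $e_0<k<c$.

\subsection{Negative discs}
Fix $k>e_0$ and write $K=K_k$. The support function of $K$ is
$$
h\colon TN\to\R,\qquad h(v):=\max\{p(v)\mid (q,p)\in K\}\quad\text{for }v\in T_qN.
$$
Each fibre of $K$ is the closure of the corresponding fibre of $\{H<k\}$, so $h$ is continuous. It is positively homogeneous and subadditive on fibres, and $|h(v)|\le R|v|$, where $R:=\max_K|p|$.

\begin{df}
Let $S$ be a compact oriented surface. The \textit{action} of a smooth map $w\colon S\to N$ is
$$
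\A(w):=\int_{\partial S}h(\partial_tw)\,dt-\int_Sw^*\sigma,
$$
where $t$ is any positive parametrisation of the boundary. We call $w$ \textit{negative} if $\A(w)<0$.
\end{df}

The next lemma is a form of the duality between the Lagrangian and Hamiltonian definitions of $c$ in \cite{CIPP}. We write $\D\subset\mathbb C$ for the closed unit disc.

\begin{lem}\label{lem:disc}
If $e_0<k<c$, there is a negative disc $u\colon\D\to N$.
\end{lem}
\begin{proof}
Suppose there is none. A sphere on which $\sigma$ has positive integral would give a negative disc with constant boundary. Hence $\sigma$ vanishes on $\pi_2(N)$, and $\widetilde\sigma=d\theta$ for some $\theta$. By Stokes' theorem, $\int(h-\theta)(\dot\gamma)\,dt\ge0$ for all closed curves $\gamma$ in $\widetilde N$.

Fix $x_0\in\widetilde N$, and let $f(x)$ be the infimum of $\int(h-\theta)(\dot\gamma)\,dt$ over all paths from $x_0$ to $x$. Then $f$ is finite, and $f(y)-f(x)\le\int(h-\theta)(\dot\gamma)\,dt$ for every path from $x$ to $y$. So $f$ is locally Lipschitz, and $(\theta+df)(v)\le h(v)$ for all $v$ wherever $f$ is differentiable. As the fibres of $K$ are convex, this means that $\widetilde H(\theta+df)\le k$ almost everywhere.

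Let $\delta>0$, and let $\{\chi_j\}$ be a locally finite partition of unity on $\widetilde N$ with compact supports contained in charts. By Jensen's inequality, a sufficiently fine mollification $f_j$ of $f$ in the $j$th chart satisfies $\widetilde H(\theta+df_j)\le k+\delta$ on the support of $\chi_j$. The function $f':=\sum\chi_jf_j$ has differential
$$
df'=\sum\chi_j\,df_j+\sum(f_j-f)\,d\chi_j,
$$
and the last sum can be made uniformly small. Convexity then gives $\widetilde H(\theta+df')\le k+2\delta$ everywhere. Hence $c\le k$, a contradiction.
\end{proof}

\subsection{A criterion for displaceability}
In this subsection $Q$ is any closed manifold with a closed 2-form $\sigma$. Let $\phi_s$, $s\in[0,1]$, be an isotopy of $Q$ generated by vector fields $X_s$, and put
$$
\alpha:=\int_0^1\phi_s^*(\iota_{X_s}\sigma)\,ds.
$$
By \eqref{eq:hamilton}, a trajectory $(q_s,p_s)$ of the Hamiltonian $p(X_s(q))$ satisfies $q_s=\phi_s(q_0)$ and $\frac{d}{ds}(p_s\circ d\phi_s)=\phi_s^*(\iota_{X_s}\sigma)$. For $f\in C^\infty(Q)$, the Hamiltonian $-f\circ\pi$ generates translation by $df$. Both flows are complete. Composing them gives a Hamiltonian diffeomorphism $\Phi(q,p)=(\phi_1(q),p')$ with
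\begin{equation}\label{eq:lift}
p'\circ d\phi_1=p+df+\alpha.
\end{equation}

\begin{pr}\label{pr:criterion}
Let $K\subset T^*Q$ be compact, and let $h\colon TQ\to\R$ be a continuous function with $p(v)\le h(v)$ whenever $(q,p)\in K$ and $v\in T_qQ$. Suppose there are a vector field $V$ on $Q$ and an isotopy $\phi_s$ such that
$$
g:=h(d\phi_1(V))+h(-V)-\alpha(V)
$$
has negative integral against every $V$-invariant probability measure. Then $K$ is displaceable.
\end{pr}
\begin{proof}
We first find $f$ with $df(V)>g$, by a standard averaging argument (compare \cite{Sullivan,LS}). The invariant probability measures form a compact set, so there is a smooth $g'>g$ that still has negative integral against each of them. Let $\varphi^t$ be the flow of $V$. For large $T$ the average $g'_T:=\frac1T\int_0^Tg'\circ\varphi^t\,dt$ is negative everywhere. Indeed, otherwise a limit of measures carried by long orbit segments would be invariant and give $g'$ a non-negative integral. The function
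$$
f:=-\frac1T\int_0^T(T-t)\,g'\circ\varphi^t\,dt
$$
satisfies $df(V)=g'-g'_T>g$.

Let $\Phi$ be as in \eqref{eq:lift}. If both $(q,p)$ and $\Phi(q,p)$ lie in $K$, then
\begin{align*}
h(d\phi_1(V))\ge p'(d\phi_1(V))&=p(V)+df(V)+\alpha(V)\\
&>-h(-V)+g+\alpha(V)=h(d\phi_1(V)),
\end{align*}
which is absurd.
\end{proof}

If $\kappa$ is a closed orbit of $V$, the integral of $g$ over one period is the action of the cylinder that $\kappa$ sweeps out:
\begin{equation}\label{eq:cylinder}
\int g(\kappa(t))\,dt=\A(w),\qquad w(s,t):=\phi_s(\kappa(t)).
\end{equation}
Here and below, cylinders are oriented by $ds\wedge dt$.

\section{Loops of diffeomorphisms}\label{sec:loops}

\begin{df}
A \textit{capped loop} is a smooth family $\phi_{s,t}$ of diffeomorphisms of $N$, with $(s,t)\in[0,1]\times\R/\Z$, which equals the identity when $s=0$ and when $t$ is near $0$. Its \textit{action function} $a_\phi\colon N\to\R$ assigns to $q$ the action of the cylinder $(s,t)\mapsto\phi_{s,t}(q)$.
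\end{df}

The function $a_\phi$ is continuous. Capped loops can be concatenated in the variable $t$, and their action functions then add.

\begin{thm}\label{thm:loop}
If there is a negative disc, then there is a capped loop $\phi$ with $a_\phi<0$ on all of $N$.
\end{thm}

We first make the action negative at one point, then on average against a given measure, and finally everywhere.

\begin{lem}\label{lem:point}
If there is a negative disc, then there are $q_0\in N$ and capped loops $\phi$ with $a_\phi(q_0)$ arbitrarily negative.
\end{lem}
\begin{proof}
Let $u$ be a negative disc and $q_0:=u(1)$. Let $\gamma\colon\R/\Z\to\partial\D$ be monotone of degree one and equal to $1$ near $t=0$. Put $w(s,t):=u(1-s+s\gamma(t))$, so that $\A(w)=\A(u)$. Choose a smooth family of vector fields $X_{s,t}$, vanishing for $t$ near $0$, with $X_{s,t}(w(s,t))=\partial_sw(s,t)$. Integrating in $s$ gives a capped loop with $\phi_{s,t}(q_0)=w(s,t)$. Now concatenate it with itself many times.
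\end{proof}

\begin{lem}\label{lem:conjugate}
Let $\phi$ be a capped loop and let $\psi_r$, $r\in[0,1]$, be an isotopy of $N$ whose trajectories all have length at most $L$. Then there is a capped loop $\phi'$ with $a_{\phi'}\le a_\phi\circ\psi_1+2RL$.
\end{lem}
\begin{proof}
Let $\beta\colon[0,1]\to[0,1]$ be monotone, equal to $0$ near $0$ and to $1$ near $1$. Set
$$
\phi'_{s,t}:=\begin{cases}
\psi_{s\beta(3t)},&0\le t\le\frac13,\\
\phi_{s,3t-1}\circ\psi_s,&\frac13\le t\le\frac23,\\
\psi_{s\beta(3-3t)},&\frac23\le t\le1.
\end{cases}
$$
Fix $q$. The two outer pieces of the cylinder of $q$ lie in a curve. So they carry no flux of $\sigma$, and each adds at most $RL$ to the boundary integral. The boundary integral of the middle piece is the one in $a_\phi(\psi_1(q))$.

To compare the fluxes, apply Stokes' theorem to $(r,s,t)\mapsto\phi_{s,t}(\psi_r(q))$ on the prism $\{r\ge s\}\subset[0,1]^3$. This map has rank at most one on the faces $s=0$, $t=0$ and $t=1$. The remaining faces, $r=s$ and $r=1$, are the middle piece and the $\phi$-cylinder of $\psi_1(q)$. Their fluxes therefore agree.
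\end{proof}

\begin{lem}\label{lem:measure}
If there is a negative disc, then for every Borel probability measure $\mu$ on $N$ there is a capped loop $\phi'$ with $\int a_{\phi'}\,d\mu<0$.
\end{lem}
\begin{proof}
Let $L$ be the diameter of $N$. By Lemma \ref{lem:point} there are a capped loop $\phi$ and a non-empty open set $B$ on which $a_\phi<-2RL-1$. Let $C:=\max|a_\phi|$.

Write $\Cut(x)$ for the cut locus of $x$. The relation $y\in\Cut(x)$ is closed and symmetric, and each cut locus has zero volume. By Fubini's theorem,
$$
\int_N\mu(\Cut(x))\,d\!\vol(x)=\int_N\vol(\Cut(y))\,d\mu(y)=0.
$$
So we can choose $x\in B$ with $\mu(\Cut(x))=0$. Given $\delta>0$, choose a compact set $E\subset N\setminus\Cut(x)$ with $\mu(E)\ge1-\delta$.

The map $\exp_x$ identifies a star-shaped open set $U\subset T_xN$ with $N\setminus\Cut(x)$. Let $\chi\colon U\to[0,1]$ have compact support and equal $1$ on all segments from $0$ to $\exp_x^{-1}(E)$. The flow of $-\chi(v)v$, extended to $N$ by the identity, moves points towards $x$ along minimising geodesics. Its trajectories therefore have length at most $L$, however long it runs, and it eventually carries $E$ into $B$. Lemma \ref{lem:conjugate} now gives $\phi'$ with
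$$
\int a_{\phi'}\,d\mu\le-(1-\delta)(2RL+1)+\delta C+2RL.
$$
This is negative for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loop}]
Let $\mathcal C\subset C^0(N)$ be the convex hull of all action functions. Suppose $\mathcal C$ is disjoint from the open convex cone of everywhere negative functions. By the Hahn-Banach theorem, some non-zero continuous functional is non-positive on this cone and non-negative on $\mathcal C$. After scaling it is a probability measure, which contradicts Lemma \ref{lem:measure}.

Hence some finite convex combination of action functions is everywhere negative. We may take its coefficients to be rational. Clearing denominators gives $\sum m_ja_{\phi^j}<0$ with integers $m_j\ge0$. The concatenation of $m_j$ copies of each $\phi^j$ is the required capped loop.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\subsection{Below the critical value}
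\begin{proof}[Proof of Theorem \ref{thm:main} for $k<c$]
We may assume $e_0<k<c$. Lemma \ref{lem:disc} and Theorem \ref{thm:loop} give a capped loop $\phi$ with $a_\phi<0$. Let $Q:=N\times S^1$, and pull $\sigma$ and $h$ back from $N$. Then $T^*Q=T^*N\times T^*S^1$ symplectically, and $p(v)\le h(v)$ on $K\times S^1$.

We apply Proposition \ref{pr:criterion} to $V=\partial_t$ and the isotopy $(q,t)\mapsto(\phi_{s,t}(q),t)$. By \eqref{eq:cylinder}, the integral of $g$ over the orbit $\{q\}\times S^1$ is $a_\phi(q)<0$. Every invariant probability measure is an average of these orbits. So $K\times S^1$ is displaceable.
\end{proof}

\subsection{At and above the critical value}
We need a standard consequence of the theory of generating functions.

\begin{lem}\label{lem:gf}
Let $Q$ be closed and connected. Let $\Gamma\subset(T^*Q,-d\lambda)$ be the image of the zero section under a compactly supported Hamiltonian diffeomorphism, and let $F$ be a primitive of $\lambda|_\Gamma$. For every $\rho\in C^\infty(Q)$ there is $(q,p)\in\Gamma$ with
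$$
p=-d\rho_q\qquad\text{and}\qquad\rho(q)\le\min\rho+\max F-\min F.
$$
\end{lem}
\begin{proof}
By \cite{Sikorav}, $\Gamma$ has a generating function $S(q,\xi)$ that is quadratic at infinity. We may assume that $S$ equals $F$ on the fibrewise critical set. Let $q_0$ be a minimum of $\rho$, and take $\Z/2$ coefficients. The minimax value of $S+\rho$ for the class of a point is a critical value \cite{Viterbo}. By its definition it is at most the minimax value of $S(q_0,\cdot)+\rho(q_0)$. The latter is a critical value of that function, so it is at most $\max F+\min\rho$. A critical point of $S+\rho$ is a point $(q,p)\in\Gamma$ with $p=-d\rho_q$, and its critical value is $F(q,p)+\rho(q)$.
\end{proof}

\begin{pr}\label{pr:rigid}
Let $Q$ be closed and connected, and let $K\subset(T^*Q,\omega_\sigma)$ be compact. If the lift of $K$ to $T^*\widetilde Q$ contains the graph of a primitive $\theta$ of $\widetilde\sigma$, then $K$ is not displaceable.
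\end{pr}
\begin{proof}
Suppose that a compactly supported Hamiltonian displaces $K$. Lift it to $T^*\widetilde Q$, and pull it back by $(q,p)\mapsto(q,p+\theta_q)$. This map pulls $\omega_{\widetilde\sigma}$ back to $-d\lambda$. Call the resulting Hamiltonian $G_t$. Since $\theta$ is bounded, there is $C>0$ such that $|G_t|\le C$, $|\partial_pG_t|\le C$, and $G_t=0$ for $|p|\ge C$. Since $K$ is compact, there is $\delta>0$ such that the time-one map sends the zero section into $\{|p|>\delta\}$.

Put $b:=2(C^2+C)$. Choose a smooth proper function $\rho\ge0$ on $\widetilde Q$ with $\min\rho=0$ and $|d\rho|\le\delta$. Modify it on $\{\rho>b+1\}$ so that it stays above $b$ there and is constant outside a compact set. Let $\chi\colon\widetilde Q\to[0,1]$ have compact support and equal $1$ on the $(C+1)$-neighbourhood of $\{\rho\le b\}$. If $\widetilde Q$ is not compact, we replace it by the double of a large compact connected domain, to which $\chi$ and $\rho$ extend by constants.

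Trajectories of $\chi G_t$ that start on the zero section satisfy $|p|\le C$ and $|\dot q|\le C$. On the time-one image of the zero section, the primitive $F=\int_0^1(p(\dot q)-\chi G_t)\,dt$ therefore satisfies $|F|\le b/2$. By Lemma \ref{lem:gf}, one of these trajectories ends at a point with $\rho(q)\le b$ and $|p|\le\delta$. Since $|\dot q|\le C$, the whole trajectory lies over the interior of $\{\chi=1\}$. It is thus a trajectory of $G_t$, which contradicts the choice of $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $k\ge c$]
If $K_k\times S^1$ were displaceable, so would be $K_{k'}\times S^1$ for some $k'>k\ge c$. The lift of $K_{k'}$ contains the graph of a primitive of $\widetilde\sigma$. Pulling this primitive back to $\widetilde N\times\R$, we contradict Proposition \ref{pr:rigid} for $Q=N\times S^1$.

The last assertion of the theorem follows, since every compact set lies in some $K_k$.
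\end{proof}

\section{Displacement without stabilisation}\label{sec:unstable}

We now apply Proposition \ref{pr:criterion} on $N$ itself, with a vector field that has few invariant measures. The following is due to Wilson \cite{Wilson} for $n=3$. For $n\ge4$ it is Asimov's theorem on non-singular Morse-Smale flows \cite{Asimov}.

\begin{thm}\label{thm:wilson}
If $n\ge3$ and $\chi(N)=0$, then $N$ has a smooth nowhere vanishing vector field with finitely many closed orbits, such that the $\omega$-limit set of every point is one of these orbits.
\end{thm}

By Poincar\'e recurrence, all invariant probability measures of such a field are carried by its closed orbits. In view of \eqref{eq:cylinder}, we only have to move a link.

\begin{lem}\label{lem:link}
Suppose that $n\ge4$ and there is a negative disc, or that $n=3$ and there is an embedded negative disc. Let $\kappa_1,\dots,\kappa_l$ be disjoint embedded oriented circles in $N$. Then there is an isotopy $\phi_s$ of $N$ such that all the cylinders $\phi_s(\kappa_i(t))$ are negative.
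\end{lem}
\begin{proof}
By the isotopy extension theorem, it suffices to find an isotopy of the link. Let $u$ be the given disc.

Suppose $n\ge4$. Homotope $\kappa_i$ so that it makes an excursion along a fixed path to $u(1)$ and back. Then homotope it across $m$ copies of $u$. The resulting cylinder has action $m\A(u)+C_i$, with $C_i$ independent of $m$, so it is negative for large $m$. Since $n\ge4$, a generic $C^1$-small perturbation of this homotopy, fixed at $s=0$, consists of embeddings of the link. The action is $C^1$-continuous, so it stays negative.

Suppose $n=3$. Extend $u$ to an embedding $U\colon\D'\times I\to N$, where $\D'$ is a slightly larger disc, $I$ is an interval around $0$, and $U(\cdot,0)|_\D=u$. We work in these coordinates and write $\sigma=d\eta$ there. Let $e(\vartheta,z)$ be the value of $h-\eta$ on the vector $\partial_\vartheta$ at the point $(e^{i\vartheta},z)$. Then $\int_0^{2\pi}e(\vartheta,0)\,d\vartheta=\A(u)$. After shrinking $I$ we have
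$$
-\delta:=\int_0^{2\pi}\max_{z\in I}e(\vartheta,z)\,d\vartheta<0.
$$
Choose disjoint closed intervals $I_1,\dots,I_l\subset I$. After a first isotopy, the link meets $\D'\times I_i$ exactly in the arc $\{1\}\times I_i$, and this arc lies on $\kappa_i$ and is oriented by $z$. To see this, note that there are small disjoint boxes around points of the $\kappa_i$ with this property. They can be given either orientation by reflecting $\D'$ in the real axis. The disc theorem \cite[Ch.~8]{Hirsch} then moves them to the boxes $\D'\times I_i$.

Let $\gamma_m\colon I_i\to\partial\D$ wind monotonically $m$ times in the positive direction and equal $1$ near the endpoints. The arcs
$$
z\mapsto(1-s+s\gamma_m(z),z),\qquad s\in[0,1],
$$
are graphs over $I_i$, so they define a second isotopy of the link. By subadditivity of $h$, the integral of $h-\eta$ along the final helix is at most $-m\delta+C$, with $C$ independent of $m$. By Stokes' theorem, the action of each total cylinder differs from this integral by a constant independent of $m$. It is therefore negative for large $m$.
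\end{proof}

\begin{lem}\label{lem:embedded}
Let $n=3$ and $k>e_0$. If $\sigma$ is not weakly exact, or if $N$ is orientable and $c=\infty$, then there is an embedded negative disc.
\end{lem}
\begin{proof}
Suppose $\sigma$ has non-zero integral over an embedded sphere. Then the complement of a small disc in that sphere, suitably oriented, is negative.

Suppose $\sigma$ has non-zero integral $\tau$ over an embedded two-sided torus. Identify a neighbourhood of it with $\R^2/\Z^2\times(-1,1)$. For small $\delta>0$, the map $(x,y)\mapsto(x,y,\delta(x+\sqrt2y))$ embeds the disc of radius $m$. As $\delta\to0$, its flux tends to $\pi m^2\tau+O(m)$, while its boundary has length $O(m)$. For large $m$ and the right orientation, this disc is negative.

If $\sigma$ is not weakly exact, the classes on which it vanishes form a proper $\pi_1$-invariant subgroup of $\pi_2(N)$. By the sphere and projective plane theorems \cite[Ch.~4]{Hempel}, some class outside this subgroup is represented by an embedded sphere or by the double cover of a projective plane. The latter has zero flux, so we obtain a sphere as above.

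It remains to show that $c<\infty$ if $N$ is orientable and $\sigma$ integrates to zero over all embedded spheres and tori. These surfaces span the null space of the Thurston seminorm on $H_2(N;\R)$ \cite[Theorem 1]{Thurston}, and the $\ell^1$-seminorm is twice the Thurston seminorm \cite[Corollary 6.18]{Gabai}. Hence $|\int_z\sigma|\le C\|z\|_1$ for all smooth singular 2-cycles $z$. By the Hahn-Banach theorem, $\int_z\sigma=\beta(z)+\eta(\partial z)$ for all smooth 2-chains $z$, where $\beta$ is a bounded 2-cochain and $\eta$ is a 1-cochain.

Let $u$ be a disc whose boundary has length $\ell\ge1$. At the cost of changing the flux by $O(\ell)$, we may assume that its boundary consists of $O(\ell)$ edges of a fixed triangulation. Then $u$ is represented by $O(\ell)$ singular simplices. Since $\eta$ is bounded on the finitely many edges, $|\int u^*\sigma|\le C'\ell$. Passing to iterates $u(z^m)$ removes the restriction $\ell\ge1$. For large $k'$ the set $K_{k'}$ contains $\{|p|\le C'\}$, so it has no negative disc. Thus $c\le k'$ by Lemma \ref{lem:disc}.
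\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unstable}]
For $k\ge c$, Theorem \ref{thm:main} shows that $K_k$ is not displaceable. So we may assume $e_0<k<c$.

If $n\ge3$, Lemma \ref{lem:disc} or Lemma \ref{lem:embedded} provides the disc needed in Lemma \ref{lem:link}. We apply that lemma to the closed orbits of the vector field in Theorem \ref{thm:wilson}, and conclude by Proposition \ref{pr:criterion} and \eqref{eq:cylinder}.

If $n=2$, then $N$ is aspherical, so only case (c) can occur. Then $N=\T^2$ and $\int\sigma\ne0$. Take $V=\partial_y$ and $\phi_s(x,y)=(x+ms,y)$ with $m\in\Z$. Every orbit sweeps out a cylinder of action $O(1)-m\int\sigma$, which is negative for suitable $m$.
\end{proof}

\begin{rem}\label{rem:three}
For $n=3$, the proof displaces $K_k$ whenever there is an embedded negative disc. When $c<\infty$ we see no reason for such a disc to exist, since all negative discs might have knotted boundary.
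\end{rem}

\section{A counterexample on the two-torus}\label{sec:torus}

\subsection{The magnetic form}
Our example is of the type found by Contreras, Macarini and Paternain \cite{CMP}, in which energy levels just below $c$ are of contact type. Benedetti and Ritter \cite{BR} showed that the domains they bound have non-zero symplectic cohomology. These are not Liouville domains, so the usual obstruction to displacement does not apply. Indeed, they are stably displaceable by Theorem \ref{thm:main}.

Let $\T^2=\R^2/\Z^2$, with polar coordinates $(\varrho,\varphi)$ around the origin. Let $\zeta\colon\R\to[0,1]$ be smooth and supported in $[\frac18,\frac38]$, with $\zeta^{-1}(1)=\{\frac14\}$. Put
$$
\theta:=\zeta(\varrho)\,\varrho\,d\varphi,\qquad\sigma:=d\theta=b\,dx\wedge dy,\qquad b=\zeta'+\zeta/\varrho.
$$
Then $|\theta|\le1$, and $b>0$ wherever $|\theta|=1$. Every primitive of $\widetilde\sigma$ has the same integral as $\theta$ along the circle $\varrho=\frac14$, so it has norm at least $1$ somewhere. Hence $c=\frac12$.

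It is convenient to work with $\Omega:=-\omega_\sigma=d(\lambda-\theta)$. We write $p=(r\cos\vartheta,r\sin\vartheta)$.

\subsection{A deformation of the symplectic form}
We deform $\Omega$ inside a subcritical disc bundle until the zero section becomes Lagrangian.

\begin{lem}\label{lem:deform}
There are $a>0$ and $r_1\in(0,1)$ with the following property. For each $r_0\in(r_1,1)$ there is a smooth family of 1-forms $\mu_s$ on $T^*\T^2$, $s\in[0,1]$, with $\mu_0=0$ and such that:
\begin{enumerate}
\item $\Omega+d\mu_s$ is symplectic;
\item near $\{r\ge r_0\}$ we have $\mu_s=a_s\,d\vartheta$, for constants $a_s$ with $a_1=a$;
\item $\lambda-\theta+\mu_1$ vanishes on the zero section.
\end{enumerate}
\end{lem}
\begin{proof}
Since $|\theta|<1$ on the compact set $\{b\le0\}$, we can choose $a>0$ with $a|b|<1-|\theta|$ there. On $\{r>0\}$ put $\nu:=a\,d\vartheta-\theta$ and $\beta_t:=\lambda+t\nu$, for $t\in[0,1]$. Let
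$$
e_1:=\cos\vartheta\,dx+\sin\vartheta\,dy,\qquad e_2:=-\sin\vartheta\,dx+\cos\vartheta\,dy,
$$
and write $\theta=\theta_1e_1+\theta_2e_2$. Then $d\beta_t=dr\wedge e_1+r\,d\vartheta\wedge e_2-tb\,e_1\wedge e_2$. With $\Upsilon:=dr\wedge e_1\wedge d\vartheta\wedge e_2$ we obtain
$$
(d\beta_t)^2=2r\,\Upsilon,\qquad dr\wedge\beta_t\wedge d\beta_t=\big(r(r-t\theta_1)+t^2ab\big)\,\Upsilon.
$$
At $r=1$ the last coefficient is positive for all $t$. Where $b\le0$ this follows from the choice of $a$. Where $b>0$, the terms $1-t\theta_1$ and $t^2ab$ are non-negative and do not both vanish. Choose $r_1$ so that the coefficient stays positive for $r_1\le r\le1$.

Let $\chi(r)$ be non-increasing, equal to $1$ on $[0,r_1]$ and to $0$ near $[r_0,\infty)$. Put $t=t(s,r):=1-s\chi(r)$ and $\Lambda_s:=e^{B(t-1)}\beta_t$, where $B$ is a constant. Writing $d\beta_t$ for the differential at fixed $t$, we have
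$$
(d\Lambda_s)^2=e^{2B(t-1)}\Big((d\beta_t)^2+2\,\partial_rt\;dr\wedge(B\beta_t+\nu)\wedge d\beta_t\Big).
$$
Here $\partial_rt\ge0$, and $\partial_rt=0$ outside $[r_1,r_0]$. So for large $B$, each $d\Lambda_s$ is symplectic on $\{r>0\}$. Define
$$
\mu_s:=\Lambda_s-(1-s)e^{-Bs}a\,d\vartheta-(\lambda-\theta).
$$
For $r\le r_1$ we have $\lambda-\theta+\mu_s=e^{-Bs}(\lambda-(1-s)\theta)$. Thus $\mu_s$ extends smoothly over the zero section, and (a) and (c) hold. Property (b) holds with $a_s=a(1-(1-s)e^{-Bs})$.
\end{proof}

\subsection{Two disjoint exact tori}
We use two known results. Every exact Lagrangian torus in the standard $T^*\T^2$ is Hamiltonian isotopic to the zero section \cite[Theorem B]{DGI}. Every closed exact Lagrangian in a cotangent bundle meets the zero section \cite{Gromov}. Together they show that any two exact Lagrangian tori in $T^*\T^2$ intersect.

\begin{proof}[Proof of Theorem \ref{thm:counter}]
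Let $r_0\in(r_1,1)$ and $K:=\{r\le r_0\}$. Suppose that a compactly supported Hamiltonian diffeomorphism $\Phi$ displaces $K$. We perform the deformation of Lemma \ref{lem:deform} in both $K$ and $\Phi(K)$. That is, we put
$$
\mu_s':=(\Phi^{-1})^*\mu_s,\qquad\Xi_s:=\lambda-\theta+\mu_s+\mu_s'.
$$
The forms $d\mu_s$ and $d\mu_s'$ are supported in the disjoint sets $K$ and $\Phi(K)$. Hence $d\Xi_s$ is symplectic.

Define $Y_s$ by $\iota_{Y_s}d\Xi_s=-\partial_s\Xi_s$. Outside a compact set this equation reads $\iota_{Y_s}\Omega=-2\dot a_s\,d\vartheta$. By \eqref{eq:hamilton}, $Y_s$ is therefore bounded in the flat metric. Its flow $\Theta_s$ is complete, and $\Theta_1^*\Xi_1-\Xi_0$ is exact by Cartan's formula.

Let $j\colon\T^2\to T^*\T^2$ be the zero section, and abbreviate $\mu=\mu_1$ and $\mu'=\mu_1'$. Both $\mu'$ and $\Phi^*\mu$ are closed on $K$. By (c) and the exactness of $\Phi^*\Xi_0-\Xi_0$, we have $j^*\Xi_1=j^*\mu'$, and $j^*\Phi^*\Xi_1$ differs from $j^*\Phi^*\mu$ by an exact form. So
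$$
j_0:=\Theta_1^{-1}\circ j\qquad\text{and}\qquad j_1:=\Theta_1^{-1}\circ\Phi\circ j
$$
are disjoint Lagrangian embeddings into $(T^*\T^2,\Omega)$. Both are homotopic to $j$, and
$$
[j_0^*\Xi_0]=[j^*\mu'],\qquad[j_1^*\Xi_0]=[j^*\Phi^*\mu]\qquad\text{in }H^1(\T^2;\R).
$$

We claim that these two classes are equal. Let $\xi$ be a closed 1-form on $\T^2$, pulled back to $T^*\T^2$. Since $\mu=\mu'$ near infinity, $\mu\wedge\mu'$ has compact support. Stokes' theorem and a change of variables give
$$
\int d\mu\wedge\mu'\wedge\xi=\int d\mu'\wedge\mu\wedge\xi=\int d\mu\wedge\Phi^*\mu\wedge\Phi^*\xi.
$$
The closed form $d\mu$ is supported in the interior of $K$, and by (b) it has integral $2\pi a$ over each fibre. So it represents $2\pi a$ times the Thom class of $K$. The forms $\mu'\wedge\xi$ and $\Phi^*\mu\wedge\Phi^*\xi$ are closed on $K$, and $\Phi^*\xi$ is cohomologous to $\xi$. Hence
$$
\int_{\T^2}j^*\mu'\wedge\xi=\int_{\T^2}j^*\Phi^*\mu\wedge\xi,
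$$
and the claim follows from Poincar\'e duality.

Let $\xi_0$ be a closed 1-form representing the common class. The map $(q,p)\mapsto(q,p-\theta_q-\xi_0)$ pulls $\lambda$ back to $\Xi_0-\xi_0$. It therefore carries the images of $j_0$ and $j_1$ to disjoint exact Lagrangian tori in the standard $T^*\T^2$. This is impossible, so $K_k$ is not displaceable for any $k>r_1^2/2$.

Finally, suppose that $\Phi$ displaces the connected hypersurface $H^{-1}(k)=\partial K_k$. Then $K_k$ and $\Phi(K_k)$ are either disjoint, or one lies in the interior of the other. The first case has just been excluded, and the second contradicts preservation of volume.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Capacities}
For $A\subset M$, the $\pi_1$-sensitive Hofer-Zehnder capacity $c^\circ_{HZ}(A)$ is defined like the usual Hofer-Zehnder capacity, but only orbits that are contractible in $M$ are taken into account. Let $e$ denote Hofer's displacement energy, which is finite on displaceable compact sets.

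\begin{thm}[Schlenk {\cite[Theorem 1.1]{Schlenk}}]\label{thm:schlenk}
If $M$ is geometrically bounded and $A\subset M$, then $c^\circ_{HZ}(A)\le4\,e(A\times S^1)$, where the displacement energy is taken in $M\times T^*S^1$.
\end{thm}

\begin{proof}[Proof of Corollary \ref{cor:hz}]
Magnetic cotangent bundles are geometrically bounded \cite{CGK}. The corollary follows from Theorems \ref{thm:main} and \ref{thm:schlenk}.
\end{proof}

\subsection{Periodic orbits}
Suppose a compact regular hypersurface has a neighbourhood of finite capacity $c^\circ_{HZ}$. Then almost every nearby level carries a contractible closed characteristic \cite{MS,Schlenk}. This gives a result for Hamiltonians that need not be convex.

\begin{cor}
Let $G\colon T^*N\to\R$ be smooth and proper. If $\widetilde\sigma$ has no bounded primitive, then almost every non-empty level of $G$ carries a contractible periodic orbit. For arbitrary $\sigma$ and convex $H$, the same holds for almost every non-empty level of $G$ contained in $\{H<c(H,\sigma)\}$.\qed
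\end{cor}

\subsection{Amenable fundamental groups}
If $\pi_1(N)$ is amenable and $\sigma$ is not exact, then $c=\infty$ \cite{Paternain}. Theorems \ref{thm:main} and \ref{thm:unstable} then give the following.

\begin{cor}
Suppose that $\pi_1(N)$ is amenable and $\sigma$ is not exact. Then every compact subset of $(T^*N,\omega_\sigma)$ is stably displaceable. If moreover $N$ is orientable and $\chi(N)=0$, then every compact subset is displaceable.\qed
\end{cor}

The last statement applies to the quotient of any simply connected solvable Lie group by a lattice. Butler and Paternain \cite{BP} proved it for a class of such quotients, and expected it to hold for all of them.

\end{document}
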